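\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\app}{\mathrm{app}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\fa}{\mathfrak{a}}

\begin{document}

\title{Inverse modified scattering and complete expansions\\
for two-dimensional gravity water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
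\maketitle

\begin{abstract}
We construct modified wave operators for two-dimensional gravity water waves, both in infinite depth and over a flat bottom at any finite depth. Every profile whose Fourier transform is smooth and compactly supported away from the origin, however large, is attained by a smooth future-global solution. The solution decays like $t^{-1/2}$ and scatters with an explicit logarithmic phase correction. It has an expansion to all orders, finitely many terms of which determine it. In finite depth these appear to be the first nontrivial solutions known to disperse.
\end{abstract}

\tableofcontents

\section{Introduction}

The gravity water wave equations govern an inviscid, incompressible, irrotational fluid with a free surface. In two dimensions, with gravity normalised to one and the fluid occupying $\{-h<y<\eta(t,x)\}$ for some $0<h\le\infty$, they read
\begin{equation}\label{ww}
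\partial_t\eta=G(\eta)\psi,\qquad
\partial_t\psi=-\eta-\frac12\psi_x^2+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)},\qquad x\in\R .
\end{equation}
Here $\psi$, taken modulo constants, is the surface trace of the harmonic velocity potential $\phi$, which has $\phi_y=0$ on the bottom, and $G(\eta)\psi=(\phi_y-\eta_x\phi_x)|_{y=\eta}$. Put
\[
\tau(\xi)=\tanh(h|\xi|),\qquad \Lambda(\xi)=\sqrt{|\xi|\tau(\xi)},\qquad \sigma(\xi)=\xi^2-\Lambda(\xi)^4,\qquad Z=\eta+i\Lambda(D)\psi,
\]
with $\tau=1$ if $h=\infty$. The linearisation of \eqref{ww} at rest is $\partial_tZ+i\Lambda Z=0$.

This paper constructs solutions of \eqref{ww} from their behaviour as $t\to\infty$. That behaviour involves the function
\begin{equation}\label{beta}
\beta=\beta_0-\frac{4\xi^2\Lambda^2+4\xi\Lambda\Lambda'\sigma+h\sigma^2}{8\Lambda^3(h-\Lambda'^2)},\qquad
\beta_0=\xi^2\Lambda\,\frac{9-10\tau^2+9\tau^4}{16\tau^4},
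\end{equation}
where $\beta=\beta_0=\frac12|\xi|^{5/2}$ if $h=\infty$. The Fourier transform is normalised to be unitary.

\begin{theorem}[Modified wave operator]\label{thm:1}
Let $0<h\le\infty$ and let $\hat f\in C_c^\infty(\R\setminus\{0\};\mathbb C)$ be arbitrary. Define
\begin{equation}\label{p}
p(t)=e^{-it\Lambda(D)-i\Gamma(D)\log t}f,\qquad \Gamma=\frac{\beta\,|\hat f|^2}{|\Lambda''|}.
\end{equation}
There are $T_0$ and a smooth solution of \eqref{ww} on $[T_0,\infty)$ such that, for every $s\ge0$ and $t\ge T_0$,
\[
\|Z(t)-p(t)\|_{H^s}\le C_s\,t^{-1/2},\qquad \|Z(t)-p(t)\|_{W^{s,\infty}}\le C_s\,t^{-1}.
\]
In particular $\|Z(t)\|_{W^{s,\infty}}\le C_st^{-1/2}$.
\end{theorem}

\begin{remark}[Modified scattering]
The coefficient $\beta_0$ is Stokes's frequency correction \cite{Whi}, and the other term of $\beta$ comes from the mean flow. Their sum is the classical modulation coefficient \cite{HO}. It is analytic on $\R\setminus\{0\}$ and positive for large $|\xi|$. Hence $\Gamma\not\equiv0$ when $f\neq0$, and $e^{it\Lambda}Z(t)$ then has no limit in $L^2$.
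\end{remark}

The proof gives much more precise asymptotics. Let $\Phi(t,x)$ be the critical value of $\xi\mapsto x\xi-t\Lambda(\xi)$.

\begin{theorem}[Complete expansion]\label{thm:2}
For every $K$, the solution of Theorem \ref{thm:1} agrees, up to $O(t^{-K})$ in every $H^s$, with a finite sum
\[
Z_0(t,x)+\sum_{n\ne0}a_n(t,x/t)\,e^{in\Phi(t,x)} .
\]
The mean flow $Z_0$ and the amplitudes $a_n$ vary on the scale $t$, and are computed from $f$ by an explicit recursion.
\end{theorem}

\begin{theorem}[Uniqueness]\label{thm:3}
No other smooth solution agrees with this expansion to a sufficiently high finite order.
\end{theorem}

Precise statements are in Section \ref{sec:precise}. The strategy is the one Schlue and Taylor \cite{ST} used for the Vlasov--Poisson system. If perturbations grow at most like a power of $t$ when evolved backwards, then the size of that power does not matter, provided one has approximate solutions of arbitrarily high order. For water waves both ingredients must be built, and in finite depth the polynomial bound is the main difficulty.

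\subsection{Earlier results and the small data regime}

Three questions make up a scattering theory for \eqref{ww}.
\begin{enumerate}
\item[(i)] Which Cauchy data lead to a solution with a scattering profile?
\item[(ii)] Which profiles occur?
\item[(iii)] Does the profile determine the solution?
\end{enumerate}
For small localised data in infinite depth, (i) was answered by Ionescu--Pusateri \cite{IP} and Alazard--Delort \cite{AD}, after Wu's almost global result \cite{Wu09}. Other proofs and weaker hypotheses are in \cite{IT,Wa18,AIT}. These works obtain a small profile from the data, and do not prescribe it. Theorem \ref{thm:1} answers (ii) for a dense class of profiles of any size, and Theorem \ref{thm:3} is a partial answer to (iii). We know of no earlier modified wave operator for \eqref{ww}, even for small profiles.

Less is known in finite depth. There are small solitary waves, so small solutions need not disperse, and the normal form is singular at zero frequency. Harrop-Griffiths, Ifrim and Tataru \cite{HGIT} proved that data of size $\varepsilon$ live for time $\varepsilon^{-2}$. They point out that they obtain only short time bounds for the linearised equation, in contrast with infinite depth \cite{HIT}. Wave packets are approximated by the cubic Schr\"odinger equation on the same time scale \cite{DSW}. Global dispersing solutions in finite depth are known in three dimensions \cite{Wa19}, where decay is faster. We know of none in two.

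Ming, Rousset and Tzvetkov \cite{MRT} constructed multi-solitons for water waves with surface tension backwards from infinity, using high order approximate solutions with exponentially small errors. For the one-dimensional cubic Schr\"odinger equation, modified wave operators go back to Ozawa \cite{Oz}. Large profiles have recently been treated by Kawamoto--Mizutani \cite{KM} and Shen--Wu \cite{SW}.

\subsection{Further remarks on the main results}

\begin{remark}[Size of the solutions]
The conserved energy $\frac12\int(\eta^2+\psi G(\eta)\psi)\,dx$ equals $\frac12\|f\|_{L^2}^2$, so every value occurs. In infinite depth $\sup|\Gamma|$ is invariant under the scaling symmetry, so Theorem \ref{thm:1} cannot be reduced to small profiles. Left-moving and right-moving waves may both be present.
\end{remark}

\begin{remark}[Scope]
Question (i) is not addressed, and a large solution is not claimed to exist for all $t<T_0$. The support condition on $\hat f$ keeps the packet strictly slower than long waves. Surface tension is excluded because it creates three-wave resonances at nonzero frequencies.
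\end{remark}

\subsection{Overview of the proof}

\subsubsection*{The approximate solutions}
The harmonics $e^{in\Phi}$ with $n\ne0,1$ are non-resonant, and their amplitudes are found by division. The mean flow is found by integrating from $t=\infty$. In finite depth it acts back on the first harmonic, nonlocally and at the critical rate $t^{-1}$. However, it is driven only by the modulus of that harmonic and changes only its phase. The recursion is therefore triangular and needs no smallness.

\subsubsection*{Existence of the solution}
We solve backwards from a time $T_f$, at which the solution equals the approximate one. The standard energy estimate has coefficient $t^{-1/2}$ and permits growth like $e^{C\sqrt{T_f}}$, which no algebraic accuracy can offset. We improve the coefficient to $C/t$.

At frequencies away from zero this is done with a modified energy, in the tradition of \cite{Sh,HIT}. Near zero frequency a long wave shifts the phase of the packet by its primitive, which the energy does not control. We add that primitive to the norm, with a weight depending on time, and subtract the induced shift of the first and second harmonics. A weight at zero frequency followed by two normal form steps also appears in \cite{DSW}, for a packet with one carrier frequency on a bounded slow time interval.

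\subsection{Outline of the paper}
Section \ref{sec:prelim} collects the tools and Section \ref{sec:precise} states the results precisely. The approximate solutions are built in Section \ref{sec:approx}. Section \ref{sec:finite} contains the energy estimates, and Section \ref{sec:proof} takes the limit $T_f\to\infty$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and the dispersion relation}

The depth $h$ and the profile $f$ are fixed. Constants may depend on them and on indices of regularity and accuracy, but never on a time interval. We write $\|\cdot\|$ for the $L^2$ norm, $\langle u,w\rangle=\int u\bar w$, $u^+=u$ and $u^-=\bar u$. A \emph{multiplier} is a function of $\xi$ which is bounded near $0$, smooth elsewhere, and a symbol at infinity. We use
\[
\sH=-i\operatorname{sgn}D,\qquad \sT=\sH\tau(D),\qquad \sJ=\partial_x\Lambda^{-1},\qquad G_0=G(0)=\Lambda^2=\sT\partial_x .
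\]
Thus $\eta=\re Z$ and $\psi_x=\sJ\im Z$. We pass freely between $Z$ and $U=(\eta,\psi)$. The space $\cH^s$ has norm
\[
\|U\|_s=\|\eta\|_{H^s}+\|\Lambda\psi\|_{H^{s-1/2}} .
\]
We write \eqref{ww} as $\partial_tU=\cF(U)$. A \emph{smooth solution} is one which is $C^\infty$ in time with values in $\cH^\infty=\bigcap_s\cH^s$.

Let $s_0$ be a large absolute integer. Standard pseudodifferential calculus, applied after splitting off low frequencies, gives
\begin{equation}\label{comm}
\|[\Lambda,g]w\|+\|[\sH,g]w\|\lesssim\|g\|_{W^{s_0,\infty}}\|w\|_{H^{-1/2}} .
\end{equation}

For $\xi>0$ and $h<\infty$ one computes
\[
-4\Lambda^3\Lambda''=\big(\tau-h\xi(1-\tau^2)\big)^2+4h^2\xi^2\tau^2(1-\tau^2)>0 .
\]
So, in every depth, $\Lambda$ is even, and increasing and strictly concave on $(0,\infty)$. It follows that $\Lambda'$ maps $\R\setminus\{0\}$ diffeomorphically onto $\{0<|v|<\sqrt h\}$, and that
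\begin{equation}\label{subadd}
\Lambda(\xi+\xi')<\Lambda(\xi)+\Lambda(\xi')\qquad\text{for }\xi,\xi'\ne0 .
\end{equation}
In particular $\Lambda(n\xi)\ne n\Lambda(\xi)$ for $\xi\neq0$ and integers $n\ne0,1$.

\subsection{The Dirichlet--Neumann operator}

Define the surface velocities and the Taylor coefficient by
\[
B=\frac{G(\eta)\psi+\eta_x\psi_x}{1+\eta_x^2},\qquad V=\psi_x-B\eta_x,\qquad \fa=1+\partial_tB+VB_x .
\]
We use the shape derivative formula \cite{La05,La13}
\begin{equation}\label{shape}
(DG(\eta)\dot\eta)\psi=-G(\eta)(B\dot\eta)-\partial_x(V\dot\eta).
\end{equation}
The next result is a form of facts which are well known in two dimensions; the expansion is that of \cite{CS}.

\begin{proposition}[Structure of $G$]\label{prop:DN}
Let $s\ge1$ be an integer and let $\eta\in H^\infty$ be sufficiently small in $W^{2s+2,\infty}$. Then
\[
G(\eta)=G_0+\partial_xM(\eta)\partial_x,\qquad M(\eta)=\sum_{n\ge1}M_n(\eta),
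\]
where $M_n$ comes from an $n$-linear map, of norm at most $C_s^n$, from $W^{2s+2,\infty}$ to the bounded operators $H^{-s}\to H^s$. Each $M_n(\eta)$ is a finite linear combination of compositions of $\partial_x$, $\sT$ and multiplication by $\eta$, and $M_1(\eta)=-\eta-\sT\eta\sT$.
\end{proposition}

\begin{proof}
Put $g=G(\eta)\psi$ and $\lambda=\psi_x-ig$. The function $\phi_x-i\phi_y$ is holomorphic, and on the surface $(\phi_x-i\phi_y)\,d(x+i\eta)=\lambda\,dx$. It is real on the bottom, so it extends by reflection to $\{-2h-\eta<y<\eta\}$. Cauchy's formula at a point of the surface, multiplied by $1+i\eta_x$, gives
\[
\lambda=-i\sH\lambda+(1+i\sH)\mathsf E\bar\lambda+\frac1{\pi i}\partial_x(K_1\lambda-K_2\bar\lambda),\qquad \mathsf E=e^{-2h|D|}.
\]
Here $K_j$ has kernel $\log(1+id_j)$, with
\[
d_1=\frac{\eta(x)-\eta(x')}{x-x'},\qquad d_2=\frac{\eta(x)+\eta(x')}{x-x'+2ih},
\]
and $\mathsf E=K_2=0$ if $h=\infty$. Let $\mathsf A=\pi^{-1}\re(K_1-K_2)$ and $\mathsf B=\pi^{-1}\im(K_1+K_2)$. The imaginary part of the identity is
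\[
g=\sT\psi_x+\partial_x(1+\mathsf E)^{-1}(\mathsf A\psi_x+\mathsf Bg).
\]
This gives the stated form of $G$, with $M=(1+\mathsf E-\mathsf B\partial_x)^{-1}(\mathsf A+\mathsf B\sT)$, once $\mathsf A$ and $\mathsf B$ are shown to be small from $H^{-s-1}$ to $H^s$.

Expand the logarithms. For $n\ge2$, the derivatives of $d_j^n$ up to order $2s+1$ are bounded by $(C_s\|\eta\|_{W^{2s+2,\infty}})^n\langle x-x'\rangle^{-2}$, and Schur's test applies. It also applies to $d_j$ cut off to $|x-x'|\le1$. The rest of $d_j$ consists of multiplication by $\eta$ composed with convolutions whose symbols are bounded and rapidly decreasing. A Neumann series now gives the bounds on $M_n$.

Finally, \eqref{shape} with $\dot\eta=\eta$ shows that $nM_n(\eta)\psi_x$ is the part of degree $n$ in $\eta$ of $-(\sT+M\partial_x)(\eta B)-\eta V$. The last assertions follow by induction.
\end{proof}

\subsection{Linearisation and local existence}

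Let $\cL(U)=D\cF(U)$. For $\dot U=(\dot\eta,\dot\psi)$, formula \eqref{shape} gives
\begin{equation}\label{lin}
\cL_1\dot U=G(\eta)(\dot\psi-B\dot\eta)-\partial_x(V\dot\eta),\qquad
\cL_2\dot U=B\,\cL_1\dot U-\dot\eta-V\dot\psi_x+BV\dot\eta_x .
\end{equation}
Proposition \ref{prop:DN} has the following consequences.
\begin{itemize}
\item[(F1)] For every $s$ there is $s'$ such that $\cF:\cH^{s'}\to\cH^s$ is smooth, with bounded derivatives, on bounded sets on which $\|\eta\|_{W^{s'-1,\infty}}$ is small.
\item[(F2)] In the same sense, $U\mapsto\cL(U)$ is smooth from $\cH^{s_0}$ to the bounded operators $\cH^{3/2}\to\cH^{1/2}$.
\end{itemize}

As in \cite{La05} we use Alinhac's good unknown. Set $\zeta=\dot\eta$, $\omega=\dot\psi-B\dot\eta$ and
\[
z=\mathcal G\dot U:=\zeta+i\Lambda\omega .
\]
If $B$ is bounded in $W^{1,\infty}$, then
\begin{equation}\label{good}
\|\dot U\|_0\lesssim\|\mathcal G\dot U\|\lesssim\|\dot U\|_{1/2}.
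\end{equation}
By \eqref{lin}, the equation $\partial_t\dot U=\cL(U)\dot U+\dot F$ becomes
\begin{equation}\label{L}
\partial_tz=Lz+F,\qquad
Lz=-i\Lambda z+\partial_x\big(M(\eta)\omega_x-V\zeta\big)-i\Lambda\big((\fa-1)\zeta+V\omega_x\big),
\end{equation}
with $F=\mathcal G\dot F$. Since $\zeta=\re z$ and $\omega_x=\sJ\im z$, the operator $L$ is real-linear in $z$.

We quote the local theory in the following form; see \cite{Wu97}, \cite[Chapter 4]{La13} and \cite{HIT,HGIT}.

\begin{theorem}[Local existence]\label{thm:local}
There is $N_1$ with the following property. Let $U(t_0)\in\cH^\infty$ satisfy $\inf(h+\eta)>0$ and $\inf\fa>0$, with $\fa$ computed from the equation. Then there is a unique smooth solution near $t_0$. Suppose that it exists on a bounded interval $I\ni t_0$, with $\|U\|_{N_1}\le A$, $h+\eta\ge1/A$ and $\fa\ge1/A$ there. Then it extends past the endpoints of $I$, and for each $s$ the quantity $\sup_I\|U\|_s$ is bounded in terms of $A$, $|I|$ and $\|U(t_0)\|_{s+1}$.
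\end{theorem}

\subsection{Modulated waves}

Let $\mathcal K=\operatorname{supp}\hat f$ and $\mathcal V=\Lambda'(\mathcal K)$. For $v=x/t$ near $\mathcal V$, define $k=k(v)$ by $\Lambda'(k)=v$. Then
\[
\Phi=xk-t\Lambda(k),\qquad \Phi_x=k,\qquad \Phi_t=-\Lambda(k).
\]
In formulae for amplitudes, $\Lambda,\sigma,\tau,\beta,\Gamma$ are evaluated at $k$. The leading amplitude is
\[
\alpha=t^{-1/2}We^{-i\Gamma\log t},\qquad W(v)=e^{i\pi/4}|\Lambda''(k)|^{-1/2}\hat f(k),\qquad\text{so that }\Gamma=\beta|W|^2 .
\]

The class $\cA^\mu$ consists of smooth functions $a(t,v)$ supported in $v\in\mathcal V$, and the class $\cS^\mu$ of smooth functions $u(t,x)$, which satisfy respectively
\[
|(t\partial_t)^j\partial_v^la|\lesssim t^{-\mu}(\log t)^{C},\qquad
\|(t\partial_t)^j(t\partial_x)^lu\|\lesssim t^{\frac12-\mu}(\log t)^{C},
\]
for all $j,l$ and $t\ge2$. The power $C$ may depend on the function and on $j,l$. We say that $ae^{in\Phi}$ and $u$ have \emph{order} $\mu$. A function is \emph{negligible} if it and all its time derivatives are $O(t^{-K})$ in $H^s$ for all $K,s$.

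Identifying $a$ with $a(t,x/t)$, we have $\cA^\mu\subset\cS^\mu$. The Sobolev inequality at scale $t$ gives $\cS^\mu\cS^\nu\subset\cS^{\mu+\nu}$ and $\cS^\mu\cA^\nu\subset\cA^{\mu+\nu}$. Put
\[
\gamma=1\ \text{ if }h<\infty,\qquad \gamma=\tfrac12\ \text{ if }h=\infty .
\]
By Plancherel's theorem, the operators $\partial_x$, $\Lambda$, $\sJ$, $\sT$ raise the order of an element of $\cS^\mu$ by at least $1$, $\gamma$, $1-\gamma$, $0$ respectively. The solution operator of $\partial_t+i\Lambda$ from infinity,
\begin{equation}\label{W}
\mathcal Wu(t)=-\int_0^\infty e^{it'\Lambda}u(t+t')\,dt',
\end{equation}
commutes with $\partial_t$ and $\partial_x$. It therefore maps $\cS^{\mu+1}$ to $\cS^\mu$ for $\mu>1/2$.

\begin{proposition}[Stationary phase]\label{prop:WKB}
Let $m$ be a multiplier, $a\in\cA^\mu$ and $n\neq0$. The following hold up to negligible errors.
\begin{enumerate}
\item[(i)] The spectrum of $ae^{in\Phi}$ lies in any given neighbourhood of $n\mathcal K$, and $m(D)(ae^{in\Phi})=be^{in\Phi}$ with $b-m(nk)a\in\cA^{\mu+1}$.
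\item[(ii)] $(\partial_t+i\Lambda)(ae^{i\Phi})=be^{i\Phi}$ with $b-(\partial_t+\frac1{2t})a\in\cA^{\mu+2}$, the derivative of $a$ being taken at fixed $v$.
\item[(iii)] $m(D)p=be^{i\Phi}$ with $b-m(k)\alpha\in\cA^{3/2}$.
\end{enumerate}
Moreover, with constants controlled by finitely many derivatives of $m$ near $\mathcal K$,
\begin{equation}\label{pdecay}
\|m(D)p\|_{W^{s,\infty}}\lesssim t^{-1/2},\qquad \|m(D)p-m(k)\alpha e^{i\Phi}\|_{W^{s,\infty}}\lesssim t^{-5/4}.
\end{equation}
\end{proposition}

\begin{proof}
Non-stationary phase gives the spectral localisation, so $m$ may be taken in $C_c^\infty(\R\setminus\{0\})$. The rest is the stationary phase expansion \cite[\S7.7]{Ho} with large parameter $t$. Its terms are differential operators applied to the amplitude, so they are supported in $\mathcal V$, and they can be summed asymptotically. For (ii), the first terms of $e^{-i\Phi}i\Lambda(D)(ae^{i\Phi})$ are $i\Lambda(k)a+\Lambda'(k)a_x+\frac12\Lambda''(k)k_xa$, and $\Lambda'(k)=v$, $\Lambda''(k)k_x=1/t$. For (iii), the factor $e^{-i\Gamma\log t}$ is treated as part of the amplitude; its derivatives cost only logarithms.
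\end{proof}

\section{Precise versions of the main results}\label{sec:precise}

\begin{theorem}[Approximate solutions]\label{thm:approx}
For $\nu=1,\frac32,2,\dots$ there are finite sums
\begin{equation}\label{sum}
Z_{[\nu]}=Z_0+\sum_{n\ne0}a_ne^{in\Phi},\qquad Z_0\in\cS^1,\quad a_1-\alpha\in\cA^{3/2},\quad a_n\in\cA^1\ (n\ne1),
\end{equation}
defined recursively from $f$, and a function $Z_\app$, such that for all $j,s,\nu$ and large $t$,
\begin{gather}
\|\partial_t^j(Z_\app-Z_{[\nu]})\|_{H^s}\lesssim t^{-\nu}(\log t)^C,\label{A1}\\
t^{-1/2}\|\partial_t^j(Z_\app-p)\|_{H^s}+\|\partial_t^j(Z_\app-p)\|_{W^{s,\infty}}+\|\partial_t^j\sJ(Z_\app-p)\|_{W^{s,\infty}}\lesssim t^{-1}.\label{A2}
\end{gather}
The residual $R=\partial_tU_\app-\cF(U_\app)$ satisfies $\|\partial_t^jR\|_s\lesssim t^{-K}$ for all $j,s,K$ and large $t$.
\end{theorem}

\begin{theorem}[Existence and expansion]\label{thm:exist}
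There are $T_0$ and a smooth solution $U$ on $[T_0,\infty)$ such that $\|U-U_\app\|_s\le C_{s,K}\,t^{-K}$ for all $s$ and $K$.
\end{theorem}

\begin{theorem}[Uniqueness]\label{thm:unique}
There are an absolute integer $N_0$ and a number $\nu_*=\nu_*(f,h)$ with the following property. Any smooth solution $U'$ defined for large $t$ which satisfies $\|U'-U_{[\nu_*+1]}\|_{N_0}=O(t^{-\nu_*})$ coincides with $U$.
\end{theorem}

Theorems \ref{thm:1}, \ref{thm:2} and \ref{thm:3} follow at once from these three.

\section{Approximate solutions}\label{sec:approx}

\subsection{Notation and the basic interactions}

In terms of $Z$, the system is
\[
\cR(Z):=\partial_tZ+i\Lambda Z-\partial_x\cP-i\Lambda\cQ=0,\qquad
\cP=M(\eta)\psi_x,\quad \cQ=\tfrac12(1+\eta_x^2)B^2-\tfrac12\psi_x^2 .
\]
The quadratic and cubic terms are
\begin{equation}\label{P23}
\begin{gathered}
\cP_2=-\eta\psi_x-\sT(\eta G_0\psi),\qquad \cQ_2=\tfrac12\big((G_0\psi)^2-\psi_x^2\big),\\
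\partial_x\cP_3=G_0\big(\eta G_0(\eta G_0\psi)\big)+\tfrac12G_0(\eta^2\psi_{xx})+\tfrac12\partial_x^2(\eta^2G_0\psi),\qquad
\cQ_3=(\partial_x\cP_2+\eta_x\psi_x)\,G_0\psi .
\end{gathered}
\end{equation}

Let $Z$ be a sum of the form \eqref{sum}. By Propositions \ref{prop:DN} and \ref{prop:WKB}, each Taylor term of $\cP$ and $\cQ$ is again a finite sum of harmonics, up to a negligible error. Orders add under multiplication, so the term of degree $d$ has order at least $d/2$. The Taylor remainder after degree $d$ contains at least $d-1$ factors of $\eta$. By Proposition \ref{prop:DN} it is $O(t^{-(d-1)/2})$ in every $H^s$, as are its time derivatives. Thus $\cR(Z)$ has an asymptotic series
\[
\cR(Z)\sim\cR_0+\sum_{n\ne0}\cR_ne^{in\Phi},
\]
with finitely many terms below any given order. We call the zeroth harmonic the \emph{mean}. We say that $Z$ has \emph{accuracy} $\nu$ if
\begin{equation}\label{acc}
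\cR_1\in\cA^{\nu+3/2},\qquad \cR_n\in\cA^{\nu+1}\quad(n\ne0,1),\qquad \cR_0\in\cS^{\nu+2}.
\end{equation}
To leading order, $\partial_t+i\Lambda$ multiplies the $n$-th harmonic by
\[
e_n=i\big(\Lambda(nk)-n\Lambda(k)\big),
\]
which does not vanish on $\mathcal V$ for $n\ne0,1$.

\begin{proposition}[Leading interactions]\label{prop:inter}
Let $a\in\cA^\mu$. In (i) and (iv), the errors are one order higher than the terms computed.
\begin{enumerate}
\item[(i)] The means of $\cP_2$ and $\cQ_2$ at $Z=ae^{i\Phi}$ are $-\frac k{2\Lambda}|a|^2$ and $-\frac\sigma{4\Lambda^2}|a|^2$.
\item[(ii)] If $h=\infty$, two oscillating terms of orders $\mu,\mu'$ contribute a term of order $\mu+\mu'+1$ to the mean of $\cQ_2$.
\item[(iii)] The quadratic interaction of $ae^{i\Phi}$ with $Z_0=\eta_0+i\Lambda\psi_0\in\cS^{\mu'}$ contributes $i\mathcal D[Z_0]a$ to $\cR_1$, modulo $\cA^{\mu+\mu'+\gamma}$. Here
\[
\mathcal D[Z_0]=k\,\partial_x\psi_0+\frac{\sigma}{2\Lambda}\eta_0
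\]
is real-valued.
\item[(iv)] There are amplitudes $a_{\pm2}[a]$, pointwise quadratic in $(a,\bar a)$, which cancel the contribution of $\cP_2,\cQ_2$ at $ae^{i\Phi}$ to $\cR_{\pm2}$. Their quadratic interaction with $ae^{i\Phi}$, together with the cubic terms in $a$, contributes $i\beta_0|a|^2a$ to $\cR_1$.
\end{enumerate}
The leading terms in (i) and (iv) are pointwise algebraic identities, and so may be linearised in $a$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:WKB}, a multiplier acting on an oscillating term may be replaced by its value. Write $ae^{i\Phi}=Ae^{i\vartheta}$ with $A=|a|$. To leading order,
\[
\eta=A\cos\vartheta,\qquad \psi_x=k\Lambda^{-1}A\cos\vartheta,\qquad G_0\psi=\Lambda A\sin\vartheta .
\]
The product $\eta G_0\psi$ then has zero mean, and (i) follows. For (ii), the symbol of $\cQ_2$ at frequencies $\xi,-\xi$ is $\frac12(\Lambda^4-\xi^2)=0$.

For (iii), $G_0\psi_0=\Lambda\im Z_0$ has order $\mu'+\gamma$ and may be dropped. The remaining terms are $\sigma\eta_0\psi-\eta_x\partial_x\psi_0$ in the first equation of \eqref{ww} and $-\psi_x\partial_x\psi_0$ in the second. Their first harmonic in the equation for $Z$ is $-i\mathcal D[Z_0]a$.

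For (iv), put $g_2=\Lambda(2k)^2$. The second harmonics $\eta_2A^2\cos2\vartheta$ and $\psi_2A^2\sin2\vartheta$ must satisfy
\[
2\Lambda\eta_2-g_2\psi_2=\frac{k^2}\Lambda-\frac{g_2\Lambda}2,\qquad
\eta_2-2\Lambda\psi_2=-\frac14\Big(\Lambda^2+\frac{k^2}{\Lambda^2}\Big).
\]
Hence $\eta_2=|k|(3-\tau^2)/(4\tau^3)$ and $\psi_2=|k|(3+\tau^4)/(8\Lambda\tau^3)$. In the cubic terms of \eqref{P23}, the only operators which act on a mean are $\partial_x$ and $G_0$, and these raise its order by one. The computation is therefore algebraic. Collecting first harmonics gives the coefficient
\[
\frac{k^2+\Lambda^4}{4\Lambda}\eta_2+\Big(k^2-\frac{\Lambda^2g_2}2\Big)\psi_2+\frac\Lambda4(\Lambda^2g_2-k^2).
\]
Since $g_2=4|k|\tau/(1+\tau^2)$, this equals $\beta_0$.
\end{proof}

\subsection{The first approximation}

We construct $Z_{[1]}$, of accuracy $1$, with $a_1=\alpha$ and $a_{\pm2}=a_{\pm2}[\alpha]$.

\subsubsection*{Finite depth}
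Let $I=|\alpha|^2=t^{-1}|W(v)|^2$. Define $Z_0=\eta_0+i\sJ^{-1}w_0$, so that $w_0=\partial_x\psi_0$, by
\begin{equation}\label{mean}
\eta_0=-\frac{I}{h-v^2}\Big(\frac{vk}{2\Lambda}+\frac{h\sigma}{4\Lambda^2}\Big),\qquad
w_0=-\frac{I}{h-v^2}\Big(\frac{k}{2\Lambda}+\frac{v\sigma}{4\Lambda^2}\Big).
\end{equation}
The operator $\sJ^{-1}$ is bounded, so $Z_0\in\cS^1$. Choose $a_{-1},a_{\pm3}\in\cA^{3/2}$, by division by $e_n$, to cancel the terms of order $3/2$ in $\cR_{-1},\cR_{\pm3}$.

Every odd harmonic now has half-integer order, and every even one has integer order. This property is preserved by products and by the expansions of Proposition \ref{prop:WKB}. Hence the error after each leading term is a full order higher. In particular $\cR_n\in\cA^2$ for $n\ne0,1$.

For functions of the form $u=t^{-1}u_1(x/t)$ one has $\partial_tu=-\partial_x(vu)$. So \eqref{mean} solves
\[
\partial_t\eta_0+h\,\partial_xw_0=-\partial_x\Big(\frac{kI}{2\Lambda}\Big),\qquad
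\partial_tw_0+\partial_x\eta_0=-\partial_x\Big(\frac{\sigma I}{4\Lambda^2}\Big).
\]
Since $G_0\psi_0=\sT w_0=-h\,\partial_xw_0$ modulo $\cS^4$, Proposition \ref{prop:inter}(i) gives $\cR_0\in\cS^3$. Finally, \eqref{mean} and \eqref{beta} give
\begin{equation}\label{phase}
\beta_0|\alpha|^2+\mathcal D[Z_0]=\Gamma/t .
\end{equation}
As $(\partial_t+\frac1{2t})\alpha=-i\Gamma\alpha/t$, the terms of order $3/2$ in $\cR_1$ cancel. Thus $\cR_1\in\cA^{5/2}$.

\subsubsection*{Infinite depth}
Choose the oscillating terms in the same way, at first with $Z_0=0$. Then $\cR_1\in\cA^{5/2}$, because $\beta=\beta_0$, and $\cR_n\in\cA^2$ for $n\ne0,1$. Let $\cP^0,\cQ^0$ be the resulting means of $\cP,\cQ$, with terms of order three and higher omitted. We have $\cP^0\in\cS^1$, and $\cQ^0\in\cS^2$ by parity and Proposition \ref{prop:inter}(ii). Now add
\[
Z_0=-i\sJ\cP^0+i\mathcal W\big(\sJ\partial_t\cP^0+\Lambda\cQ^0\big)\in\cS^{3/2},
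\]
which solves $(\partial_t+i\Lambda)Z_0=\partial_x\cP^0+i\Lambda\cQ^0$. This changes the means of $\cP,\cQ$ by terms of order $5/2$, so $\cR_0\in\cS^3$. It changes the other harmonics by terms of order $2$. Since $\sigma=0$ and $\partial_x\psi_0\in\cS^2$, Proposition \ref{prop:inter}(iii) shows that $\cR_1$ changes only by $\cA^{5/2}$. So $Z_{[1]}$ has accuracy $1$, and \eqref{phase} holds up to a term of order $2$.

\subsection{The inductive step}

\begin{proposition}[Improving the accuracy]\label{prop:step}
Let $Z$ have accuracy $\nu\ge1$. Suppose that the first harmonic of $Z-Z_{[1]}$ has order $3/2$ and the others have order $2$. Then there is a finite sum
\[
\delta Z=be^{i\Phi}+\sum_{n\ne0,1}b_ne^{in\Phi}+\delta Z_0,\qquad b\in\cA^{\nu+1/2},\quad b_n\in\cA^{\nu+1},\quad \delta Z_0\in\cS^{\nu+1},
\]
such that $Z+\delta Z$ has accuracy $\nu+\frac12$.
\end{proposition}

\begin{proof}
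We compute the change in $\cR$ modulo the classes \eqref{acc} for $\nu+\frac12$. Terms which are at least quadratic in $\delta Z$ have order at least $2\nu+1\ge\nu+2$, and are acceptable. Put $\rho=\re(\bar\alpha b)\in\cA^{\nu+1}$.

\emph{The harmonics $n\ne0,1$.} The only terms of order $\nu+1$ are $e_nb_n$ and, for $n=\pm2$, the interaction of $\alpha$ with $b$. So we take
\[
b_n=-\cR_n/e_n+b_n',
\]
where $b'_{\pm2}$ is the derivative of $a_{\pm2}[\,\cdot\,]$ at $\alpha$ in the direction $b$, and $b'_n=0$ otherwise. Only finitely many $n$ need correction.

\emph{The mean.} The means of $\cP$ and $\cQ$ change in three ways: by the interaction of $\alpha$ with $b$; by the interaction of $\alpha$ with $b_{-1}$, which has order $\nu+\frac32$; and by terms of order at least $\nu+2$. Cubic terms in $\alpha,\alpha,b$ have no mean. After $\partial_x$ or $\Lambda$ is applied, the last two kinds lie in $\cS^{\nu+5/2}$. For the second kind in $\cQ$, when $h=\infty$, this uses Proposition \ref{prop:inter}(ii). By Proposition \ref{prop:inter}(i), we may therefore take
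\[
\delta Z_0=-\mathcal W\cR_0+Y[\rho],\qquad
Y[\rho]=-\mathcal W\Big(\partial_x\Big(\frac{k\rho}{\Lambda}\Big)+i\Lambda(D)\Big(\frac{\sigma\rho}{2\Lambda^2}\Big)\Big).
\]
This lies in $\cS^{\nu+1}$, because either $\gamma=1$ or $\sigma=0$.

\emph{The first harmonic.} The terms of order $\nu+\frac32$ come from the linear part, from $b$ interacting with $a_{\pm2}$ and $Z_0$, from $\alpha$ interacting with $b_{\pm2}$ and $\delta Z_0$, and from cubic terms in $\alpha,\alpha,b$. The derivative of $|a|^2a$ at $\alpha$ is $|\alpha|^2b+2\rho\alpha$. By Proposition \ref{prop:inter}(iii), (iv) and \eqref{phase}, it remains to solve
\[
\Big(\partial_t+\frac1{2t}+\frac{i\Gamma}t\Big)b+i\,\mathcal I[\rho]\,\alpha=g,\qquad
\mathcal I[\rho]=2\beta_0\rho+\mathcal D[Y[\rho]].
\]
Here $g\in\cA^{\nu+3/2}$ is determined by $\cR(Z)$, and $\mathcal I[\rho]$ is real-valued. Write $(b,g)=t^{-1/2}e^{-i\Gamma\log t}(b^\sharp,g^\sharp)$. The equation becomes
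\[
\partial_tb^\sharp+i\,\mathcal I[\rho]\,W=g^\sharp,\qquad t\rho=\re(\overline Wb^\sharp).
\]
Integrating at fixed $v$, define first $\rho$ and then $b^\sharp$ by
\[
\rho=-\frac1t\int_t^\infty\re(\overline Wg^\sharp)\,dt'\in\cA^{\nu+1},\qquad
b^\sharp=-\int_t^\infty\big(g^\sharp-i\,\mathcal I[\rho]W\big)\,dt'\in\cA^\nu .
\]
Since $\re(i\,\mathcal I[\rho]|W|^2)=0$, the relation $t\rho=\re(\overline Wb^\sharp)$ holds.
\end{proof}

\subsection{Approximate solutions: the proof of Theorem \ref{thm:approx}}

Iterating Proposition \ref{prop:step} gives $Z_{[\nu]}$ of accuracy $\nu$. The increment $Z_{[\nu+1/2]}-Z_{[\nu]}$ and its time derivatives are $O(t^{-\nu}(\log t)^C)$ in every $H^s$. Let $\chi_\infty$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and set
\[
Z_\app=Z_{[1]}+\sum_\nu\chi_\infty(t/T_\nu)\big(Z_{[\nu+1/2]}-Z_{[\nu]}\big).
\]
Choose $T_\nu\to\infty$ so quickly that the $\nu$-th term and its first $\lfloor\nu\rfloor$ time derivatives are at most $2^{-\nu}t^{1-\nu}$ in $H^\nu$. Then \eqref{A1} holds. The bound for $R$ follows from \eqref{A1}, \eqref{acc} and (F1), as $\nu$ is arbitrary.

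For \eqref{A2}, all terms of $Z_\app-p$ of order $3/2$ or more are acceptable. Two kinds of terms of order $1$ remain. The second harmonics have amplitudes $t^{-1}e^{\mp2i\Gamma\log t}$ times functions of $v$, and each derivative of the logarithmic phase gains $t^{-1}\log t$. The mean \eqref{mean} consists of bounded multipliers applied to functions $t^{-1}u_1(x/t)$ with $u_1\in C_c^\infty$. The Fourier transforms of these functions are $O(t^{-1})$ in $L^1$ and $O(t^{-1/2})$ in $L^2$, with any polynomial weight. So no logarithm is lost in \eqref{A2}. \qed

\section{The finite problems}\label{sec:finite}

\begin{theorem}[Estimates for the finite problems]\label{thm:boot}
There is an absolute integer $N_0\ge\max(N_1,2s_0+1)$ with the following property. Let $N\ge N_0$ be an integer, let $K$ be large depending on $N$, and let $T_0$ be large depending on $N$ and $K$. Suppose that $U$ is a smooth solution on $[T,T_f]\subset[T_0,\infty)$, with $U(T_f)=U_\app(T_f)$ and $\|U-U_\app\|_N\le t^{-K}$. Then $\|U-U_\app\|_N\le\frac12t^{-K}$ on $[T,T_f]$.
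\end{theorem}

Until Section \ref{sec:bootproof} we assume only that $U$ is a smooth solution, on an interval of sufficiently large times, with
\begin{equation}\label{weak}
\|U-U_\app\|_N\le t^{-2}.
\end{equation}
Only the case $N=N_0$ is used before Section \ref{sec:top}.

\subsection{The coefficients of the linearised system}

If $N_0$ is large enough, then \eqref{weak}, (F1) and the equation show that $\partial_t^j(U-U_\app)=O(t^{-2})$ in $\cH^{s_0+6}$ for $j\le3$. We also have
\begin{equation}\label{pt}
\partial_tp^\pm=\mp i\Lambda p^\pm+O(t^{-3/2}),
\end{equation}
and the same after applying any multiplier. Since $B=(\eta_t+\eta_x\psi_x)/(1+\eta_x^2)$, the bound \eqref{A2} gives, in $W^{s_0+1,\infty}$,
\begin{equation}\label{coef}
(\eta,\ V,\ B,\ \fa-1,\ \partial_t\fa)=(\eta_1,\ V_1,\ B_1,\ \fa_1,\ \fa_1')+O(t^{-1}),
\end{equation}
where
\[
(\eta_1,V_1,B_1,\fa_1,\fa_1')=(\re p,\ \sJ\im p,\ \Lambda\im p,\ -\Lambda^2\re p,\ -\Lambda^3\im p).
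\]
These leading terms are $O(t^{-1/2})$. In particular the depth and $\fa$ are bounded below.

Write $L=-i\Lambda+L_1+L_2$, where $L_1$ is obtained from $L+i\Lambda$ by replacing $M(\eta),V,\fa-1$ with $M_1(\eta_1),V_1,\fa_1$. Then
\begin{equation}\label{L12}
\|L_1w\|\lesssim t^{-1/2}\|w\|_{H^1},\qquad \|L_2w\|\lesssim t^{-1}\|w\|_{H^1}.
\end{equation}

Below, $\kappa$ ranges over a fixed compact neighbourhood of $\mathcal K\cup-\mathcal K$ which avoids $0$. Let $\delta>0$ be small, with $|\kappa|\ge10\delta$. Let $\Pi$ be a smooth, even, real frequency cutoff, equal to $1$ for $|\xi|\le\delta/2$ and to $0$ for $|\xi|\ge\delta$, and let $\Pi^c=1-\Pi$. For signs $\iota,\iota'$ define
\[
T_b(q,w)=\frac1{2\pi}\iint e^{ix(\kappa+\xi)}b(\kappa,\xi)\hat q(\kappa)\hat w(\xi)\,d\kappa\,d\xi,\qquad
\Omega_{\iota\iota'}=\Lambda(\kappa+\xi)-\iota\Lambda(\kappa)-\iota'\Lambda(\xi).
\]
The operator $T_b(q,\cdot)$ has symbol $(b(D,\xi)q)(x)$. Suppose that $|\partial_\kappa^j\partial_\xi^lb|\lesssim\langle\xi\rangle^{r-l}$ for all $j,l$; we then say that $b$ has order $r$. By \eqref{pdecay}, $T_b(p^\iota,\cdot)$ is in that case a pseudodifferential operator of order $r$ with seminorms $O(t^{-1/2})$.

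\subsection{The modified energy}

A \emph{regular cubic form} is an expression
\[
\cC(z)=\re\sum_{\iota,\iota'}\langle T_{b_{\iota\iota'}}(p^\iota,z^{\iota'}),z\rangle,
\]
where the $b_{\iota\iota'}$ are independent of $t$, of order zero, and supported where $|\xi|,|\kappa+\xi|\ge\delta/2$.

\begin{proposition}[Removing regular cubic forms]\label{prop:NF}
For every regular cubic form $\cC$ there is a time-dependent quadratic form $\mathcal B$, with $|\mathcal B(z)|\lesssim t^{-1/2}\|z\|^2$, such that smooth solutions of \eqref{L} satisfy
\[
\Big|\frac d{dt}\mathcal B(z)+\cC(z)\Big|\lesssim t^{-1}\|z\|^2+t^{-1/2}\|z\|\|F\| .
\]
\end{proposition}

\begin{proof}
Let $c=\fa^{1/2}$ and $y=c\zeta+i\Lambda\omega$, so that $\|y-z\|\lesssim t^{-1/2}\|z\|$. By \eqref{L}, \eqref{comm}, \eqref{coef} and Proposition \ref{prop:DN},
\[
\partial_ty=-i\Lambda y+Ay+O_{L^2}\big(t^{-1/2}\|z\|+\|F\|\big),\qquad A=-V\partial_x-i(c-1)\Pi^c\Lambda .
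\]
By \eqref{subadd}, $\Omega_{\iota\iota'}$ does not vanish on the support of $b_{\iota\iota'}$. As $|\xi|\to\infty$, we have $\Omega_{\iota+}\to-\iota\Lambda(\kappa)\ne0$ and $\Omega_{\iota-}\sim2|\xi|^{1/2}$. Hence $n_{\iota\iota'}=ib_{\iota\iota'}/\Omega_{\iota\iota'}$ has order $0$ if $\iota'=+$, and order $-1/2$ if $\iota'=-$. Set
\[
\mathsf N_{\iota'}=\sum_\iota T_{n_{\iota\iota'}}(p^\iota,\cdot),\qquad
\mathcal B(z)=\re\langle\mathsf N_+y+\mathsf N_-\bar y,\ y\rangle .
\]
In $\frac d{dt}\mathcal B$, the terms $-i\Lambda y$ and $\mp i\Lambda p^\pm$ multiply $n_{\iota\iota'}$ by $i\Omega_{\iota\iota'}$. They therefore give $-\cC(y)=-\cC(z)+O(t^{-1}\|z\|^2)$. The remainders in \eqref{pt} and in the equation for $y$ are acceptable.

The operator $A$ contributes through $\mathsf N_+A+A^*\mathsf N_+$ and $\mathsf N_-\bar A+A^*\mathsf N_-$, where $\bar A\bar y=\overline{Ay}$. The first equals $[\mathsf N_+,A]+(A+A^*)\mathsf N_+$, which has order zero and norm $O(t^{-1})$. In the second, the transport terms again combine into a commutator and a bounded term. The terms with $(c-1)\Pi^c\Lambda$ are bounded individually, since $\mathsf N_-$ has order $-1/2$. So the second also has norm $O(t^{-1})$.
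\end{proof}

Now let $\mathcal E(z)=\int\big(\fa\zeta^2+(\Lambda\omega)^2\big)dx$. When $F=0$, equation \eqref{L} gives
\[
\frac{d\mathcal E}{dt}=\int(\partial_t\fa+V\fa_x-\fa V_x)\zeta^2\,dx+2\langle\fa\zeta,\partial_xM(\eta)\omega_x\rangle-2\langle\Lambda\omega,\Lambda(V\omega_x)\rangle .
\]
The last term equals $\int V_x(\Lambda\omega)^2dx-2\langle\Lambda\omega,[\Lambda,V]\omega_x\rangle$. For general $F$, \eqref{coef} therefore yields
\begin{equation}\label{dE}
\frac{d\mathcal E}{dt}=\cC_0(z,z)+2\re\langle F,z\rangle+O\big(t^{-1}\|z\|^2+t^{-1/2}\|z\|\|F\|\big).
\end{equation}
Here $\cC_0$ is the symmetric real-bilinear form, of norm $O(t^{-1/2})$ on $L^2$, given by
\[
\cC_0(z,z)=\int\big((\fa_1'-\partial_xV_1)\zeta^2+\partial_xV_1\,(\Lambda\omega)^2\big)dx+2\langle\zeta,\partial_xM_1(\eta_1)\omega_x\rangle-2\langle\Lambda\omega,[\Lambda,V_1]\omega_x\rangle .
\]
The symbol of $M_1$ decreases rapidly in $\xi$, and the last term has symbol $(\Lambda(\kappa+\xi)-\Lambda(\xi))\sJ(\xi)$, which has order zero at infinity. So $\cC_0(\Pi^cz,\Pi^cz)$ is a regular cubic form. Also $\cC_0(\Pi z,\Pi z)=0$ by frequency support, so that
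\begin{equation}\label{split}
\cC_0(z,z)=\cC_0(\Pi^cz,\Pi^cz)+2\,\cC_0(\Pi z,z).
\end{equation}
Define $S$ by $\cC_0(\Pi z,w)=\re\langle S,w\rangle$ for all $w$. Then
\begin{equation}\label{S}
S=\sum_{\iota,\iota'}T_{b_{\iota\iota'}}\big(p^\iota,(\Pi z)^{\iota'}\big),
\end{equation}
with new symbols $b_{\iota\iota'}$. They and all their $\kappa$-derivatives are bounded for $|\xi|\le\delta$, because the multipliers acting on $\Pi z$ are bounded and $\kappa+\xi$ stays away from $0$. The denominators $\Omega_{+\iota'}$ vanish at $\xi=0$, so $S$ needs a different treatment.

\subsection{Long waves}

For a smooth solution $z$ of \eqref{L}, define
\[
\theta=(\Lambda+t^{-1})^{-1}\Pi z,\qquad X^2=\|z\|^2+t^{-1}\|\theta\|^2 .
\]
Since $|\xi|\lesssim\Lambda(\xi)$ for $|\xi|\le\delta$,
\begin{equation}\label{th1}
\|z\|\le X\lesssim t^{1/2}\|z\|,\qquad \|\theta\|\le t^{1/2}X,\qquad \|\Lambda\theta\|+\|\theta_x\|\lesssim X .
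\end{equation}
Each term of $(L+i\Lambda)z$ is $\partial_x$ or $\Lambda$ applied to a function of size $O(t^{-1/2}\|z\|)$ in $H^{-1/2}$. This cancels the singular weight in $\theta$. Differentiating the weight in time gives a term of size $t^{-1}\|\theta\|$. Hence
\begin{equation}\label{th2}
\|\partial_t\theta+i\Lambda\theta\|\lesssim t^{-1/2}X+t\|F\| .
\end{equation}

\begin{proposition}[The response to a long wave]\label{prop:corr}
There is a function $\Theta$, depending real-linearly on $\theta(t)$ at each time, such that
\[
\|\Theta\|_{H^1}\lesssim t^{-1/2}\|\theta\|,\qquad \|\Pi\Theta\|\lesssim t^{-1}\|\theta\|,\qquad
\|(\partial_t-L)\Theta-S\|\lesssim t^{-1}X+t^{1/2}\|F\| .
\]
\end{proposition}

\begin{proof}
In this proof $\equiv$ denotes equality up to $O_{L^2}(t^{-1}X+t^{1/2}\|F\|)$. We take $\Theta=\Theta_1+\Theta_2$.

\emph{The first harmonic.} For $|\xi|\le\delta$ we have $\Omega_{-\iota'}\gtrsim1$, and
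\[
\frac{\Omega_{+\iota'}}{\Lambda(\xi)}=-\iota'+\frac{\xi}{\Lambda(\xi)}\int_0^1\Lambda'(\kappa+r\xi)\,dr .
\]
As $\xi\to0$, the ratio $|\xi|/\Lambda(\xi)$ tends to $h^{-1/2}$, which is $0$ in infinite depth. Moreover $\sup|\Lambda'(\kappa)|<\sqrt h$. So for small $\delta$ the displayed quantity is bounded away from zero. Therefore
\[
n_{\iota\iota'}=\frac{b_{\iota\iota'}\Lambda(\xi)}{i\,\Omega_{\iota\iota'}}
\]
is bounded, with all its $\kappa$-derivatives. Put $\Theta_1=\sum T_{n_{\iota\iota'}}(p^\iota,\theta^{\iota'})$. By frequency support, $\Pi\Theta_1=0$.

After a cutoff in $\kappa$, expand $n_{\iota\iota'}$ in a Fourier series in $\kappa$. This writes it as $\sum_jm_j(\kappa)m_j'(\xi)$, with $\sum_j\|m_j\|_{C^l}\|m_j'\|_{L^\infty}<\infty$ for every $l$. So $\Theta_1$ is an absolutely convergent sum of products
\begin{equation}\label{prod}
q\,\vartheta,\qquad q=m_j(D)p^\iota,\quad \vartheta=m_j'(D)\theta^{\iota'} .
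\end{equation}
The same applies to the symbols $b_{\iota\iota'}$. By \eqref{pdecay}, all these bilinear operators map $L^2$ to every $H^s$ with norm $O(t^{-1/2})$.

We have $\Lambda\theta=\Pi z-t^{-1}\theta$. Together with \eqref{pt}, \eqref{th1} and \eqref{th2}, this gives $(\partial_t+i\Lambda)\Theta_1\equiv S$. Also $L_2\Theta_1\equiv0$ by \eqref{L12}. It now suffices to find $\Theta_2$ with
\begin{equation}\label{T2}
(\partial_t+i\Lambda)\Theta_2\equiv L_1\Theta_1,\qquad \|\Theta_2\|_{H^1}\lesssim t^{-1}\|\theta\|,
\end{equation}
because then $(L_1+L_2)\Theta_2\equiv0$.

\emph{Reduction to two modulated waves.} All the bounds below involve finitely many derivatives of $m_j$, so we may treat one product \eqref{prod}. For $m\in C_c^\infty$, the convolution formula for $m(D)$ gives
\begin{equation}\label{comm2}
\|[m(D),\vartheta]g\|_{H^1}\lesssim\|g\|_{W^{1,\infty}}\|\vartheta_x\|_{H^1}\lesssim\|g\|_{W^{1,\infty}}X .
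\end{equation}
This extends to any multiplier when the spectrum of $g$ lies in a fixed compact subset of $\{|\xi|\ge2\delta\}$.

The operator $L_1$ is a linear combination of operators $m(D)\,q'\,\tilde m(D)$, applied to a function or its conjugate. Here $q'$ is a multiplier applied to $p^\pm$, $\tilde m(D)\in\{1,\sJ,\Lambda\}$, and
\[
m(D)\in\{\partial_x,\ \Lambda,\ \Lambda^2\}.
\]
By \eqref{comm2}, we may move $\tilde m(D)$ past $\vartheta$. By \eqref{pdecay}, we may then replace both waves by their leading terms, with error $O(t^{-7/4}\|\theta\|)\equiv0$. What remains are terms
\begin{equation}\label{terms}
t^{-1}m(D)\big(g\,e^{in\Phi}\vartheta\big),\qquad g=g_0(v)e^{-in\Gamma\log t},\quad n\in\{0,\pm2\},
\end{equation}
with $g_0$ smooth and supported in $\mathcal V$.

\emph{The mean.} If $n=0$, then $g=g_0(x/t)$. For $|\xi|\le\delta$ and all $\xi'$, \eqref{subadd} and $\Lambda(\xi')\le|\xi'|^{1/2}$ give
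\[
|m(\xi+\xi')|\lesssim\Lambda(\xi)+|\xi'|^{1/2}+|\xi'| .
\]
Young's inequality on the Fourier side yields $\|m(D)(g\vartheta)\|\lesssim\|\Lambda\theta\|+t^{-1/2}\|\theta\|\lesssim X$. So this term is $\equiv0$.

\emph{The second harmonic.} If $n=\pm2$, then Proposition \ref{prop:WKB}(i) and \eqref{comm2} show that \eqref{terms} is $\equiv t^{-1}m(nk)\,g\,e^{in\Phi}\vartheta$. We add to $\Theta_2$ the term
\[
t^{-1}e_n^{-1}m(nk)\,g\,e^{in\Phi}\vartheta .
\]
Apply $\partial_t+i\Lambda$, using the same two facts for $\Lambda(D)$. The result is $t^{-1}m(nk)\,g\,e^{in\Phi}\vartheta$, up to an error bounded by
\[
t^{-1}\big(X+\|\partial_t\theta\|\big)+t^{-7/4}\|\theta\| .
\]
This is acceptable by \eqref{th1} and \eqref{th2}, and \eqref{T2} follows.
\end{proof}

\begin{proposition}[Polynomial bound for the linearised system]\label{prop:lin}
There is $C_*=C_*(f,h)$ such that smooth solutions of \eqref{L} satisfy, for $t\le T$,
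\[
\|z(t)\|\lesssim\Big(\frac Tt\Big)^{C_*}T^{1/2}\|z(T)\|+\int_t^T\Big(\frac{t'}t\Big)^{C_*}t'^{\,1/2}\|F(t')\|\,dt' .
\]
\end{proposition}

\begin{proof}
Let $\tilde z=z-\Theta$. By Proposition \ref{prop:corr}, it solves \eqref{L} with source
\[
\tilde F=-S+O_{L^2}\big(t^{-1}X+t^{1/2}\|F\|\big),\qquad \|S\|\lesssim t^{-1/2}X .
\]
Let $\mathcal B$ be given by Proposition \ref{prop:NF} for the form $\cC_0(\Pi^cz,\Pi^cz)$, and set
\[
\mathcal X=\mathcal E(\tilde z)+\mathcal B(\tilde z)+t^{-1}\|\theta\|^2 .
\]
Since $\|\Theta\|\lesssim t^{-1/2}\|\theta\|$, the quantity $\mathcal X$ is comparable to $X^2$ for large $t$. By \eqref{dE}, \eqref{split} and Proposition \ref{prop:NF},
\[
\frac d{dt}(\mathcal E+\mathcal B)(\tilde z)=2\,\cC_0(\Pi\tilde z,\tilde z)-2\re\langle S,\tilde z\rangle+O\big(t^{-1}X^2+t^{1/2}X\|F\|\big).
\]
By the definition of $S$, the first two terms sum to $-2\,\cC_0(\Pi\Theta,\tilde z)=O(t^{-1}X^2)$. By \eqref{th2}, the derivative of $t^{-1}\|\theta\|^2$ obeys the same bound as the error term. Therefore
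\[
\Big|\frac{d\mathcal X}{dt}\Big|\lesssim t^{-1}\mathcal X+t^{1/2}\mathcal X^{1/2}\|F\| .
\]
Gr\"onwall's inequality and \eqref{th1} complete the proof.
\end{proof}

\subsection{The top order estimate}\label{sec:top}

\begin{proposition}[Higher derivatives of the remainder]\label{prop:top}
Let $u=U-U_\app$ satisfy \eqref{weak}, with $u(T_f)=0$. There is $C_N$ such that, for $t\le T_f$,
\[
\|u(t)\|_N\lesssim\|u(t)\|_0+\int_t^{T_f}\Big(\frac{t'}t\Big)^{C_N}\big(t'^{\,2N}\|u(t')\|_0+\|R(t')\|_{N+1}\big)\,dt' .
\]
\end{proposition}

\begin{proof}
Put $\ell=\|u\|_{N-1/2}+\|R\|_{N+1}$ and $\cL'=[\partial_x,\cL(U)]$. Since $\cF$ commutes with translations, the chain rule gives
\[
\partial_x^N\cF(U)=\cL(U)\partial_x^NU+N\cL'\partial_x^{N-1}U+\sum c_{j_1\dots j_r}D^r\cF(U)[\partial_x^{j_1}U,\dots,\partial_x^{j_r}U].
\]
In the sum, $j_1\le N-2$ and $j_2,\dots,j_r\le N/2$. Subtract the same identity for $U_\app$, which is bounded in every $\cH^s$. Apply (F2), measuring the argument with most derivatives in $\cH^{3/2}$ and the others in $\cH^{s_0}$. As $N/2+s_0\le N-\frac12$, this gives
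\[
\partial_t\partial_x^Nu=\cL(U)\partial_x^Nu+N\cL'\partial_x^{N-1}u+O_{\cH^{1/2}}(\ell).
\]

Write $\partial_x^{N-1}u=\dot U=(\dot\eta,\dot\psi)$ and $\dot\omega=\dot\psi-B\dot\eta$. The functions $\dot\eta$ and $\dot\omega$ are $O(\ell)$ in $H^{1/2}$. Let $z=\mathcal G\partial_x^Nu=\zeta+i\Lambda\omega$, so that $\zeta=\dot\eta_x$ and $\omega=\dot\omega_x+B_x\dot\eta$. Differentiating the coefficients in \eqref{lin} gives
\begin{align*}
\cL_1'\dot U&=[\partial_x,G(\eta)]\dot\omega-G(\eta)(B_x\dot\eta)-\partial_x(V_x\dot\eta),\\
\cL_2'\dot U-B\cL_1'\dot U&=B_xG(\eta)\dot\omega-V_x\omega-B_xV_x\dot\eta .
\end{align*}
By Proposition \ref{prop:DN}, the operators $G(\eta)-\sH\partial_x$ and $[\partial_x,G(\eta)]$ are bounded on $H^{1/2}$. Using \eqref{comm}, we conclude that $z$ solves \eqref{L} with
\[
F=-N\big(V_xz+B_x\sH\bar z\big)+O_{L^2}(\ell).
\]

By \eqref{dE} and \eqref{coef},
\[
\frac{d\mathcal E(z)}{dt}=\cC_N(z,z)+O\big(t^{-1}\|z\|^2+\ell\|z\|\big),
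\]
where $\cC_N(z,z)=\cC_0(z,z)-2N\re\langle\partial_xV_1\,z+\partial_xB_1\,\sH\bar z,\ z\rangle$. Since $\|\Pi z\|\lesssim\ell$, we may replace $\cC_N(z,z)$ by the regular cubic form $\cC_N(\Pi^cz,\Pi^cz)$. Proposition \ref{prop:NF} then provides $\mathcal E_N=\mathcal E+\mathcal B$, comparable to $\|z\|^2$, with
\[
\Big|\frac{d\mathcal E_N}{dt}\Big|\lesssim t^{-1}\mathcal E_N+\ell\,\mathcal E_N^{1/2}.
\]
Finally, \eqref{good} gives $\|u\|_N\lesssim\|z\|+\|u\|_0$. Splitting frequencies at $\langle\xi\rangle=t^2$ gives
\[
\|u\|_{N-1/2}\lesssim t^{-1}\|u\|_N+t^{2N}\|u\|_0 .
\]
The result follows from Gr\"onwall's inequality.
\end{proof}

\subsection{Estimates for the finite problems: the proof of Theorem \ref{thm:boot}}\label{sec:bootproof}

The constants $C_*$ and $C_N$ come from \eqref{weak}, so they do not depend on $K$. Take
\[
K\ge C_*+C_N+2N+4 .
\]
By (F2) and Taylor's formula, $u=U-U_\app$ solves $\partial_tu=\cL(U)u+\dot F$ with
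\[
\|\dot F\|_{1/2}\lesssim\|u\|_{s_0}^2+\|R\|_{1/2}\lesssim t^{-2K}.
\]
Since $u(T_f)=0$, Proposition \ref{prop:lin} and \eqref{good} give $\|u\|_0\lesssim t^{3/2-2K}$. Proposition \ref{prop:top} then gives $\|u\|_N\lesssim t^{2N+5/2-2K}$. By the choice of $K$, the time integrals in both steps are bounded uniformly in $T_f$. The last bound is at most $\frac12t^{-K}$ once $T_0$ is large. \qed

\section{The proof of the main results}\label{sec:proof}

We first compare two solutions.

\begin{proposition}[Differences of solutions]\label{prop:diff}
Let $U,U'$ be smooth solutions satisfying \eqref{weak} with $N=N_0$ on $[t,T]$, with $t$ large. Then
\[
\|(U-U')(t)\|_0\lesssim T^{C_*+1/2}\,\|(U-U')(T)\|_{1/2}.
\]
\end{proposition}

\begin{proof}
Let $d=U-U'$. By (F2) and interpolation, $z=\mathcal Gd$ solves \eqref{L} with
\[
\|F\|\lesssim\|d\|_{s_0}^2\lesssim\|d\|_0\|d\|_{2s_0}\lesssim t^{-2}\|z\| .
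\]
By Proposition \ref{prop:lin}, the function $y(t)=t^{C_*}\|z(t)\|$ satisfies
\[
y(t)\lesssim T^{C_*+1/2}\|z(T)\|+\int_t^Tt'^{\,-3/2}y(t')\,dt' .
\]
Apply Gr\"onwall's inequality and \eqref{good}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Fix $K$ and $T_0$ as in Theorem \ref{thm:boot} with $N=N_0$. For $T_f>T_0$, let $U^{T_f}$ be the solution equal to $U_\app$ at time $T_f$. While $\|U^{T_f}-U_\app\|_{N_0}\le t^{-K}$, the depth and $\fa$ are bounded below by \eqref{coef}. Theorems \ref{thm:local} and \ref{thm:boot} and a continuity argument therefore show that $U^{T_f}$ exists on $[T_0,T_f]$ and satisfies this bound there.

For $T_f'>T_f$, the two solutions differ by at most $T_f^{-K}$ in $\cH^{N_0}$ at time $T_f$. Proposition \ref{prop:diff} gives
\[
\sup_{T_0\le t\le T_f}\|U^{T_f'}-U^{T_f}\|_0\lesssim T_f^{\,C_*+1/2-K},
\]
which tends to zero. So $U^{T_f}$ converges in $\cH^0$, locally uniformly in time, to a limit $U$.

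Now let $N'\ge N_0$ and let $K'$ be large. The same continuity argument, applied to the same solutions, gives $\|U^{T_f}-U_\app\|_{N'}\le t^{-K'}$ on $[T_0',T_f]$, with $T_0'$ independent of $T_f$. By Theorem \ref{thm:local}, the $U^{T_f}$ are also uniformly bounded in $\cH^{N'-1}$ on $[T_0,T_0']$. Since $N'$ is arbitrary, interpolation gives convergence in every $\cH^s$. Hence $U$ is a smooth solution on $[T_0,\infty)$, and it inherits all these bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Let $\nu_*$ be an integer with $\nu_*\ge C_*+3$. By \eqref{A1} and Theorem \ref{thm:exist}, both $U$ and $U'$ are within $O(t^{-\nu_*})$ of $U_\app$ in $\cH^{N_0}$. In particular both satisfy \eqref{weak} for large $t$. Proposition \ref{prop:diff} gives
\[
\|(U-U')(t)\|_0\lesssim T^{\,C_*+1/2-\nu_*}\qquad\text{for all }T\ge t .
\]
Letting $T\to\infty$ shows that $U'=U$ for large $t$. Local uniqueness extends this to their common interval of existence.
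\end{proof}

\end{document}
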